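# Flows and ferromagnets with a real cluster weight: Simon's inequality and uniqueness for $1\le q\le 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grimmett expressed the two-point function of the $q$-state Potts model through mod-$q$ flows. We extend his theorem to a positive flow representation of the random-cluster model in which the real cluster weight $q$ and the flow group $\Gamma$ are chosen independently. When $1\le q\le|\Gamma|$, the representation satisfies a factorisation inequality and a comparison inequality. Taking $\Gamma=\mathbb Z_2$, we prove Grimmett's conjecture that Simon's inequality holds for all $q\in[1,2]$, and we show that it fails for every $q>2$. We then prove that for all $q\in[1,2]$, all $d\ge2$ and all $p$, the free and wired random-cluster measures on $\mathbb Z^d$ coincide. In the same range, the mass gap vanishes and the susceptibility diverges at the critical point.

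## 1. Introduction

Let $G=(V,E)$ be a finite graph without loops, with multiple edges allowed. A configuration is a set $\omega\subseteq E$ of open edges. It has $k(\omega)$ clusters and cycle rank $c(\omega)=|\omega|-|V|+k(\omega)$. We use three equivalent edge parameters:
$$
J_e\ge0,\qquad p_e=1-e^{-qJ_e},\qquad t_e=t(J_e)=\frac{p_e}{p_e+q(1-p_e)}\in[0,1).
$$
Note that $t(J)=J+O(J^2)$. Let $\mathbf P_t$ be product measure with densities $t_e$. The random-cluster measure with parameters $(p_e)$ and $q>0$ is
$$
\phi_t(\omega)=\frac{\mathbf P_t(\omega)\,q^{c(\omega)}}{Z_t}.
$$
We also write $\phi_G$ or $\phi$ for it. For $q\ge1$ it satisfies the FKG inequality and is stochastically increasing in $t$ [15, Ch. 3].

### 1.1 Previous results

**Flows.** Replace each edge $e$ by an independent Poisson($J_e$) number of parallel copies, giving a graph $G_{\mathbf P}$. Add one more edge $xy$ to get $G_{\mathbf P}^{x,y}$. Let $C(\cdot\,;q)$ count nowhere-zero mod-$q$ flows. The main theorem of [14] says that, for integers $q\ge2$,
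$$
(q-1)\,\phi(x\leftrightarrow y)=\frac{\mathbb E\,C(G^{x,y}_{\mathbf P};q)}{\mathbb E\,C(G_{\mathbf P};q)}. \tag{1}
$$
The extension to real $q$ given in [14] has terms of both signs. For integer $q$, more general correlations were treated in [4]. The mod-$q$ flow model was coupled to the random-cluster model in [16] for $q=2$ and in [23] for integer $q$; see [24] for flows with sources. In all these flow models the order of the group equals $q$.

**Simon's inequality.** Suppose that $x,z\notin W\subseteq V$ and that every path from $x$ to $z$ meets $W$. The inequality
$$
\phi(x\leftrightarrow z)\le\sum_{y\in W}\phi(x\leftrightarrow y)\,\phi(y\leftrightarrow z) \tag{2}
$$
is classical for $q=1$, where it goes back to Hammersley. For $q=2$ it is due to Simon [22], with refinements by Lieb [19] and by Duminil-Copin and Tassion [12]. Grimmett [14, §5] conjectured (2) for all $q\in[1,2]$. To my knowledge it has not been proved for any $q\in(1,2)$. Lieb's form is known to fail for $q>4$, because the planar transition is then discontinuous [9]; see the remark in [25].

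**Uniqueness on $\mathbb Z^d$.** For $q\ge1$, the free and wired measures agree for $p<p_c$, for $p$ near $1$, and for all but countably many $p$ [15]. Apart from the trivial case $q=1$, agreement at every $p$ was known for $q=2$ [2, 5, 21], and for $d=2$ with $q\le4$ [11]. Exponential decay below $p_c$ holds for all $q\ge1$ [10]. For $d\ge3$ and $1<q<2$, to my knowledge, uniqueness at $p_c$, uniqueness throughout $p>p_c$, and the vanishing of the mass gap were all open. See [17] for a recent account of what is known about the order of the transition.

### 1.2 New results

Fix an orientation of $E$ and a finite abelian group $\Gamma$ of order $r\ge2$. For $f\in\Gamma^E$, let $\partial f\in\Gamma^V$ be the net outflow. For $a\in\Gamma^V$, let $\mathcal F_a$ be the increasing event that $a$ sums to zero on every cluster. Define a non-negative measure on $\Gamma^E$ by
$$
\mu_t(f)=\phi_t\big[\,r^{-c(\omega)}\,\mathbf 1\{\operatorname{supp}f\subseteq\omega\}\big].
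$$
For $F\subseteq E$, let $t\setminus F$ be $t$ with its entries in $F$ set to zero. For $\xi\in\Gamma^F$, extended by zero to $E$, put
$$
\rho_t(F,\xi)=\mu_t\big(f|_F=\xi,\ \partial f=\partial\xi\big).
$$

**Theorem 1 (flow representation).**

(a) For all $q>0$ and $a\in\Gamma^V$, we have $\phi_t(\mathcal F_a)=\mu_t(\partial f=a)$.

(b) If $1\le q\le r$, then for all $F$, $\xi$ and $a$,
$$
\mu_t\big(f|_F=\xi,\ \partial f=a\big)\le\rho_t(F,\xi)\,\phi_{t\setminus F}(\mathcal F_{a-\partial\xi}).
$$
This is an equality when $q=r$, and it is false in general when $q>r$.

(c) Let $1\le q\le r$, and let $s\le t$ be parameter vectors with $s_e>0$ on $\operatorname{supp}\xi$. Suppose that $s=t$ on a set $F'\subseteq F$. Let $D$ be an event determined by the edges of $F'$, with $\phi_s(D)>0$. Then
$$
\rho_t(F,\xi)\le\rho_s(F,\xi)\,\frac{\phi_t(D)}{\phi_s(D)}\prod_{e\in\operatorname{supp}\xi}\frac{t_e}{s_e}.
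$$

Part (a) is elementary, and it contains (1) as the two-point case with $\Gamma=\mathbb Z_q$. The substance lies in (b) and (c), which let us use mod-2 flows at non-integer $q$.

For $A\subseteq V$, let $\mathcal F_A$ be the event that every cluster contains an even number of points of $A$. Thus $\mathcal F_{\{x,z\}}=\{x\leftrightarrow z\}$. Write $G[S]$ for the subgraph induced by $S$.

**Theorem 2 (Simon–Lieb inequalities).** Let $1\le q\le2$, and let $A,S\subseteq V$ satisfy $A\cap S=\{x\}$. Then
$$
\phi_G(\mathcal F_A)\le\sum_{y\notin S}\phi_{G[S\cup\{y\}]}(x\leftrightarrow y)\;\phi_G(\mathcal F_{A\triangle\{x,y\}}), \tag{3}
$$
$$
\phi_G(\mathcal F_A)\le\sum_{\substack{e=uy\\ u\in S,\ y\notin S}}\phi_{G[S]}(x\leftrightarrow u)\;t_e\;\phi_G(\mathcal F_{A\triangle\{x,y\}}). \tag{4}
$$
In particular (2) holds, and so does the Gaussian inequality
$$
\phi(\mathcal F_A)\le\sum_{y\in A\setminus\{x\}}\phi(x\leftrightarrow y)\,\phi(\mathcal F_{A\setminus\{x,y\}}),\qquad x\in A. \tag{5}
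$$
For every $q>2$, inequality (2) fails on some finite graph.

For $q=2$, (5) is Newman's inequality [20], which extends that of Lebowitz [18].

On $\mathbb Z^d$ with $J_e\equiv J$, let $\phi^0_J$ and $\phi^1_J$ be the free and wired measures. Put $\theta^b(J)=\phi_J^b(0\leftrightarrow\infty)$, and let $J_c\in(0,\infty)$ be the critical point.

**Theorem 3 (uniqueness).** Let $d\ge2$ and $1\le q\le2$. Then $\phi^0_J=\phi^1_J$ for every $J>0$, including $J=J_c$.

By standard equivalences [15, Ch. 4], the infinite-volume random-cluster measure is therefore always unique, and the free energy is differentiable in $J$. In particular there is no latent heat.

Write $\phi_J$ for the unique measure, $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$ and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. Define
$$
\psi(J)=-\lim_{n\to\infty}\tfrac1n\log\phi_J(0\leftrightarrow\partial\Lambda_n),\qquad \chi(J)=\sum_{z}\phi_J(0\leftrightarrow z).
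$$

**Theorem 4 (critical behaviour).** Let $d\ge2$ and $1\le q\le2$.

(a) $\sum_{u\in\partial\Lambda_n}\phi_{J_c}(0\leftrightarrow u)\ge1/d$ for all $n\ge1$.

(b) $\psi(J)\downarrow\psi(J_c)=0$ as $J\uparrow J_c$.

(c) $\chi(J)\ge 1/\big(2d(J_c-J)\big)$ for $J<J_c$.

We do not prove that there is no infinite cluster at $J_c$. Theorem 3 reduces that question to the free measure.

## 2. Proof of Theorem 1

For any $\omega$,
$$
\#\{f:\operatorname{supp}f\subseteq\omega,\ \partial f=a\}=r^{c(\omega)}\mathbf 1_{\mathcal F_a}(\omega). \tag{6}
$$
Indeed, $\omega\in\mathcal F_a$ is necessary for such an $f$ to exist. If it holds, the values on the $c(\omega)$ edges outside a spanning forest of $\omega$ may be chosen freely, and they determine the other values. Part (a) follows.

We use the following observation twice. For disjoint edge sets $\omega'$ and $T$, put
$$
\Delta(\omega',T)=c(\omega'\cup T)-c(\omega').
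$$
Add the edges of $T$ to $\omega'$ one at a time. Then $\Delta$ counts the edges whose endpoints are already connected when they are added. Hence **$\Delta$ is non-decreasing in both $\omega'$ and $T$.**

**Proof of (b).** Let $X=\operatorname{supp}\xi$ and $t^X=\prod_{e\in X}t_e$. Write $\omega=\omega'\cup\zeta$ with $\omega'\subseteq E\setminus F$ and $\zeta\subseteq F$. By (6), the number of $f$ supported in $\omega$ with $f|_F=\xi$ and $\partial f=a$ is
$$
\mathbf 1\{X\subseteq\zeta\}\;r^{c(\omega')}\,\mathbf 1_{\mathcal F_{a-\partial\xi}}(\omega').
$$
Multiply this by $\mathbf P_t(\omega)(q/r)^{c(\omega)}/Z_t$ and sum over $\omega$. We obtain
$$
\mu_t\big(f|_F=\xi,\ \partial f=a\big)=t^X\,\frac{Z_{t\setminus F}}{Z_t}\;\phi_{t\setminus F}\big[\Psi_t\,\mathbf 1_{\mathcal F_{a-\partial\xi}}\big], \tag{7}
$$
where
$$
\Psi_t(\omega')=\mathbf E\big[(q/r)^{\Delta(\omega',\,X\cup\zeta)}\big]
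$$
and $\zeta\subseteq F$ has the product law with densities $t_e$. Taking $a=\partial\xi$ gives
$$
\rho_t(F,\xi)=t^X\,\frac{Z_{t\setminus F}}{Z_t}\;\phi_{t\setminus F}[\Psi_t]. \tag{8}
$$

Since $q\le r$, the function $\Psi_t$ is non-increasing in $\omega'$. Since $q\ge1$, the FKG inequality gives
$$
\phi_{t\setminus F}\big[\Psi_t\mathbf 1_{\mathcal F_{a-\partial\xi}}\big]\le\phi_{t\setminus F}[\Psi_t]\;\phi_{t\setminus F}(\mathcal F_{a-\partial\xi}).
$$
Together with (7) and (8), this proves the inequality. If $q=r$, then $\Psi_t\equiv1$ and equality holds.

For $q>r$, take two vertices joined by edges $e,e'$ with positive parameters. Let $F=\{e\}$, $\xi=0$, and let $a\neq0$ have total sum zero. Then $\Psi_t$ and $\mathbf 1_{\mathcal F_a}$ are both strictly increasing in the state of $e'$, so the inequality is strictly reversed.

**Proof of (c).** Write (8) as
$$
\frac{\rho_t(F,\xi)}{t^X}=\phi_{t\setminus F}[\Psi_t]\cdot\frac{Z_{t\setminus F}}{Z_{t\setminus F'}}\cdot\frac{Z_{t\setminus F'}}{Z_t}.
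$$
We compare each factor with its value at $s$.

*First factor.* The function $\Psi_t(\omega')$ is non-increasing in both $t$ and $\omega'$. Hence
$$
\phi_{t\setminus F}[\Psi_t]\le\phi_{t\setminus F}[\Psi_s]\le\phi_{s\setminus F}[\Psi_s].
$$

*Second factor.* For an edge $e=uv$,
$$
Z_t/Z_{t\setminus\{e\}}=1+(q-1)\,t_e\,\phi_{t\setminus\{e\}}(u\leftrightarrow v),
$$
which is non-decreasing in $t$. Removing the edges of $F\setminus F'$ one at a time gives $Z_{t\setminus F}/Z_{t\setminus F'}\le Z_{s\setminus F}/Z_{s\setminus F'}$.

*Third factor.* Let $\zeta\subseteq F'$ have the product law with densities $t_e=s_e$. Put $H(\omega')=\mathbf E[\mathbf 1_D(\zeta)\,q^{\Delta(\omega',\zeta)}]$ for $\omega'\subseteq E\setminus F'$. Then
$$
\phi_t(D)=\frac{Z_{t\setminus F'}}{Z_t}\,\phi_{t\setminus F'}[H],\qquad \phi_s(D)=\frac{Z_{s\setminus F'}}{Z_s}\,\phi_{s\setminus F'}[H].
$$
The function $H$ is non-decreasing, so $\phi_{t\setminus F'}[H]\ge\phi_{s\setminus F'}[H]>0$. Therefore
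$$
\frac{Z_{t\setminus F'}}{Z_t}\le\frac{\phi_t(D)}{\phi_s(D)}\cdot\frac{Z_{s\setminus F'}}{Z_s}.
$$
Multiplying the three bounds proves (c). ∎

**How (1) follows.** Take $\Gamma=\mathbb Z_q$, so that $\mu_t(f)=t^{\operatorname{supp}f}/Z_t$. Consider the expected number of ways to give non-zero values with sum $j$ to the Poisson copies of $e$. It equals $e^{-2J_e}(e^{qJ_e}+q-1)/q$ for $j=0$, and $e^{-2J_e}(e^{qJ_e}-1)/q$ for $j\ne0$. The ratio of the second to the first is $t_e$. So the right side of (1) equals
$$
\sum_{j\ne0}\mu_t\big(\partial f=j\mathbf 1_x-j\mathbf 1_y\big),
$$
which is $(q-1)\phi(x\leftrightarrow y)$ by (a).

## 3. The backbone, and the inequalities of Theorem 2

In Sections 3–5 we take $1\le q\le2$ and $\Gamma=\mathbb Z_2$. We identify $f$ with its support $\eta\subseteq E$, and $\partial\eta$ with the set of vertices of odd degree. The following exploration is the backbone construction for the Ising model [1, 3].

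Fix an ordering of $E$, a vertex $x$, and a set $W\not\ni x$. Given $\eta$, start a walk at $x$. At a vertex outside $W$, examine the previously unexamined incident edges in order until one is found in $\eta$, and traverse that edge. The walk *succeeds*, and stops, when it reaches $W$. It fails if no edge is found.

The *record* of a successful walk is $\gamma=(F,\xi)$, where $F$ is the set of examined edges and $\xi=\eta\cap F$ is the set of traversed edges. If the walk ends at $y(\gamma)$, then $\partial\xi=\{x,y(\gamma)\}$. Let $\mathcal B$ be the set of all records as $\eta$ varies. It does not depend on $t$. We need two facts.

1. *The events $\{\eta\cap F=\xi\}$, for $(F,\xi)\in\mathcal B$, are disjoint.* On such an event the walk receives the same answers as the walk that produced $(F,\xi)$. It therefore follows the same route and has that record.

2. *If $x\in\partial\eta\subseteq W\cup\{x\}$, the walk succeeds.* Suppose the walk is at $v\notin W$. The number of traversed edges at $v$ is even if $v=x$ and odd otherwise. The degree of $v$ in $\eta$ has the opposite parity. So some edge of $\eta$ at $v$ is untraversed, and hence unexamined.

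Fact 1 and Theorem 1(a) give, for every parameter vector $s$,
$$
\sum_{\gamma:\,y(\gamma)=y}\rho_s(\gamma)\le\mu_s(\partial\eta=\{x,y\})=\phi_s(x\leftrightarrow y). \tag{9}
$$
If $x\in A\subseteq W\cup\{x\}$, the two facts together give
$$
\phi_t(\mathcal F_A)=\sum_{(F,\xi)\in\mathcal B}\mu_t(\eta\cap F=\xi,\ \partial\eta=A). \tag{10}
$$
By Theorem 1(b) and stochastic monotonicity, it follows that
$$
\phi_t(\mathcal F_A)\le\sum_{\gamma\in\mathcal B}\rho_t(\gamma)\,\phi_t(\mathcal F_{A\triangle\{x,y(\gamma)\}}). \tag{11}
$$

**Proof of (3).** Delete the edges with $t_e=0$, and take $W=V\setminus S$. Fix $y\notin S$. Let $s$ equal $t$ on the edges of $G[S\cup\{y\}]$ and zero elsewhere. A walk ending at $y$ traverses only these edges. Theorem 1(c), with $F'=\varnothing$ and $D$ the sure event, gives $\rho_t(\gamma)\le\rho_s(\gamma)$ for its record. By (9),
$$
\sum_{\gamma:\,y(\gamma)=y}\rho_t(\gamma)\le\phi_{G[S\cup\{y\}]}(x\leftrightarrow y).
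$$
Substituting this in (11) proves (3).

**Proof of (4).** Group the records by their last traversed edge $e=uy$. Let $s$ equal $t$ on $e$ and on the edges of $G[S]$, and zero elsewhere. As before, these records have total $\rho_t$-weight at most $\phi_s(x\leftrightarrow y)$. A pendant edge does not affect $c(\omega)$, so $\phi_s(x\leftrightarrow y)=t_e\,\phi_{G[S]}(x\leftrightarrow u)$. Now use (11).

**Proof of (2) and (5).** For (2), apply (3) with $A=\{x,z\}$ and with $S$ the component of $x$ after the separating set is removed. Only vertices $y$ of the separating set contribute. For (5), apply (3) with $S=(V\setminus A)\cup\{x\}$. In both cases, use $\phi_{G[S\cup\{y\}]}(x\leftrightarrow y)\le\phi_G(x\leftrightarrow y)$. ∎

The last assertion of Theorem 2 is proved in Section 6.

## 4. Proof of Theorem 3

The case $q=1$ is trivial, so let $1<q\le2$.

The idea is as follows. If $\phi^0_J\ne\phi^1_J$, then just below $J$ there are two small external fields, with bounded ratio, that produce different edge densities. By Theorem 1(c), every long backbone has much smaller weight in the larger field. The magnetisation in the larger field must then be small, and we show that it is not.

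Let $\alpha^b(J)$ be the $\phi^b_J$-probability that a given edge is open. We use these standard facts from [15, Chs. 4–5], where $\preceq$ denotes stochastic order.

- **(F1)** The measures $\phi^0_J$ and $\phi^1_J$ are the limits of the free and wired measures on boxes. They are invariant under lattice symmetries and are mixing.
- **(F2)** $\phi^0_J\preceq\phi^1_J\preceq\phi^0_{J'}$ for $J<J'$. This follows from monotonicity in $J$, since the two measures agree outside a countable set.
- **(F3)** If $\phi^0_J\ne\phi^1_J$, then $\alpha^0(J)<\alpha^1(J)$ and $\theta^1(J)>0$.

We also use the following identity for an edge $e=uv$ of a finite graph:
$$
\phi(e\text{ open})=\frac{p_e}{q}\big(1+(q-1)\phi(u\leftrightarrow v)\big). \tag{12}
$$
To check it, condition on the other edges. Then $e$ is open with probability $p_e$ if they connect $u$ to $v$, and with probability $t_e$ otherwise.

### 4.1 The torus with a field

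Add a ghost vertex $\mathfrak g$ to the torus $(\mathbb Z/N\mathbb Z)^d$, $N\geq3$, and join it to every vertex. Give the lattice edges coupling $J$ and the ghost edges coupling $h$. Call the resulting measure $\phi_{N,J,h}$. With $\mathbf e=(1,0,\dots,0)$, define the following functions of $(J,h)$:
$$
m_N=\phi_{N,J,h}(0\leftrightarrow\mathfrak g),\qquad \tau_N=\phi_{N,J,h}(0\leftrightarrow\mathbf e),\qquad \alpha_N=\phi_{N,J,h}(\text{the edge }0\mathbf e\text{ is open}).
$$
Paths may pass through $\mathfrak g$. All three functions are smooth and non-decreasing in $J$ and $h$. An event is called *local* if it depends on a fixed finite set of lattice edges.

**Lemma 5.**

(i) Let $N_j\to\infty$, $J_j\le J$ and $h_j\to0$. Then $\limsup_j\phi_{N_j,J_j,h_j}(U)\le\phi^1_J(U)$ for every increasing local event $U$.

(ii) If $h>0$, then $\liminf_N m_N(J,h)\ge\theta^0(J)$.

*Proof.* (i) Fix a large box $\Lambda$. With probability tending to one, all ghost edges at vertices of $\Lambda$ are closed. Given this, the configuration in $\Lambda$ is dominated by the wired measure on $\Lambda$ with coupling $J$. Let $\Lambda\uparrow\mathbb Z^d$.

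(ii) For large $N$, the configuration in $\Lambda$ dominates the free measure $\phi_\Lambda$. Given the lattice edges, the ghost edges dominate product measure with density $t(h)$. Writing $C_0$ for the cluster of $0$, we get
$$
m_N\ge\phi_\Lambda(|C_0|\ge L)\,\big(1-(1-t(h))^L\big).
$$
Let $N\to\infty$, then $\Lambda\uparrow\mathbb Z^d$, then $L\to\infty$. ∎

By inclusion–exclusion,
$$
\tau_N=2m_N-1+A_N+B_N, \tag{13}
$$
where
$$
A_N=\phi_{N,J,h}(0\not\leftrightarrow\mathfrak g,\ \mathbf e\not\leftrightarrow\mathfrak g),\qquad B_N=\phi_{N,J,h}(0\leftrightarrow\mathbf e,\ 0\not\leftrightarrow\mathfrak g).
$$
For a finite connected lattice subgraph $K\ni0$, let $I_K$ be the decreasing event that all edges incident to its vertices are closed. Closing the edges of $K$ is a bijection from $\{C_0=K\}$ to $I_K$. Hence
$$
\phi_{N,J,h}(C_0=K)=w_J(K)\,\phi_{N,J,h}(I_K),\qquad w_J(K)=(e^{qJ}-1)^{|E(K)|}q^{1-|V(K)|}. \tag{14}
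$$
The same identity holds in large wired boxes, and therefore for $\phi^1_J$.

**Lemma 6.** Let $0<\delta<J$ and $\varepsilon>0$. Then
$$
\liminf_N m_N(J-\delta,\,5d\delta)\ge\theta^1(J),\qquad \limsup_N\alpha_N(J-\delta,\,\varepsilon\delta)\le\alpha^0(J)+\varepsilon.
$$

*Proof.* Let $\widetilde Z=\sum_\omega q^{k(\omega)}\prod_{e\in\omega}(e^{qJ_e}-1)$. By (12), $\partial_{J_e}\log\widetilde Z=1+(q-1)\phi(u\leftrightarrow v)$ for $e=uv$. By symmetry,
$$
\partial_J\log\widetilde Z=dN^d\big(1+(q-1)\tau_N\big),\qquad\partial_h\log\widetilde Z=N^d\big(1+(q-1)m_N\big).
$$
Equating the mixed derivatives gives
$$
\partial_Jm_N=d\,\partial_h\tau_N. \tag{15}
$$

The function $A_N$ is non-increasing in $h$. So is $B_N$, as we see by summing (14) over the $K$ that contain $0$ and $\mathbf e$. Hence (13) and (15) give $\partial_Jm_N\le2d\,\partial_hm_N$. Thus $m_N$ is non-decreasing in the direction $(-1,2d)$, and
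$$
m_N(J-\delta,5d\delta)\ge m_N(J+\delta,d\delta).
$$
By Lemma 5(ii) and (F2), the lower limit of the right side is at least $\theta^0(J+\delta)\ge\theta^1(J)$.

For the second claim, (12) and (15) give $\partial_h\alpha_N\le\partial_h\tau_N=d^{-1}\partial_Jm_N$. Integrate over $[J-\delta,J-\delta/2]\times[0,\varepsilon\delta]$. Using the monotonicity of $\alpha_N$ and $0\le m_N\le1$, we get
$$
\frac\delta2\Big(\alpha_N(J-\delta,\varepsilon\delta)-\alpha_N(J-\delta/2,0)\Big)\le\frac{\varepsilon\delta}{d}\le\frac{\varepsilon\delta}2.
$$
By Lemma 5(i) and (F2), $\limsup_N\alpha_N(J-\delta/2,0)\le\alpha^1(J-\delta/2)\le\alpha^0(J)$. ∎

### 4.2 Two sequences of measures

Suppose for a contradiction that $\phi_J^0\ne\phi_J^1$. Abbreviate $\alpha^b=\alpha^b(J)$ and $\theta^1=\theta^1(J)$. By (F3),
$$
\theta^1>0\qquad\text{and}\qquad\varepsilon:=(\alpha^1-\alpha^0)/3>0.
$$
Take $\delta_j\downarrow0$ and set $h_j^-=\varepsilon\delta_j$ and $h_j^+=5d\delta_j$. By Lemma 6 we may choose $N_j\to\infty$ so that the measures $\phi_j^\pm=\phi_{N_j,\,J-\delta_j,\,h_j^\pm}$ satisfy
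$$
\liminf_j\phi_j^+(0\leftrightarrow\mathfrak g)\ge\theta^1,\qquad\limsup_j\phi_j^-(0\mathbf e\text{ is open})\le\alpha^0+\varepsilon. \tag{16}
$$

**Lemma 7.** $\phi_j^+(U)\to\phi_J^1(U)$ for every local event $U$.

*Proof.* By Lemma 5(i), every subsequential limit is dominated by $\phi^1_J$. Two stochastically ordered measures with the same one-edge marginals are equal. So it suffices to show that $\liminf_j\phi_j^+(0\mathbf e\text{ is open})\ge\alpha^1$.

Evaluate (13) under $\phi_j^+$. Any fixed finite set of ghost edges is closed with probability tending to one. The event that the lattice clusters of $0$ and $\mathbf e$ both have at most $L$ vertices is local and decreasing. Apply Lemma 5(i) to its complement and let $L\to\infty$. This gives
$$
\liminf_j A_{N_j}\ge\phi^1_J(0\not\leftrightarrow\infty,\ \mathbf e\not\leftrightarrow\infty).
$$
Similarly, (14), Lemma 5(i) and Fatou's lemma give
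$$
\liminf_j B_{N_j}\ge\sum_{K\ni0,\mathbf e}w_J(K)\,\phi_J^1(I_K)=\phi^1_J(0\leftrightarrow\mathbf e,\ 0\not\leftrightarrow\infty).
$$
Combining these bounds with (13) and (16), we get
$$
\liminf_j\tau_{N_j}\ge\tau^1:=\phi^1_J(0\leftrightarrow\mathbf e,\text{ or both $0$ and $\mathbf e$ lie in infinite clusters}).
$$

The complement of the last event is that one of the two vertices lies in a finite cluster not containing the other. This is an increasing union of local events. Each of them disconnects $0$ from $\mathbf e$ in all large wired boxes. Applying (12) to those boxes gives $\alpha^1\le\frac pq(1+(q-1)\tau^1)$, where $p=1-e^{-qJ}$. Applying (12) to $\phi_j^+$ completes the proof. ∎

For a set $F'$ of $L$ lattice edges, let $D(F')$ be the event that at most $(\alpha^0+2\varepsilon)L$ of them are open. By Markov's inequality and (16),
$$
\liminf_j\ \min_{|F'|=L}\phi_j^-(D(F'))\ge1-\frac{\alpha^0+\varepsilon}{\alpha^0+2\varepsilon}\ge\varepsilon. \tag{17}
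$$

Under $\phi^1_J$, the number of open edges in $F'$ has mean $(\alpha^0+3\varepsilon)L$. By (F1), the covariance of two edges tends to zero with their distance. So the variance is $o(L^2)$, uniformly in $F'$. By Chebyshev's inequality,
$$
\beta_L:=\sup_{|F'|=L}\phi^1_J(D(F'))\longrightarrow0\qquad\text{as }L\to\infty. \tag{18}
$$

### 4.3 The contradiction

Run the backbone on the torus with its ghost, taking $x=0$ and $W=\{\mathfrak g\}$. Let $\rho_j^\pm$ be the weights associated with $\phi_j^\pm$. By (10) with $A=\{0,\mathfrak g\}$,
$$
\phi_j^\pm(0\leftrightarrow\mathfrak g)=\sum_{\gamma\in\mathcal B}\rho^\pm_j(\gamma). \tag{19}
$$
Every successful walk traverses **exactly one** ghost edge, namely its last edge.

Fix $L$. Call $\gamma$ *short* if it traverses fewer than $L$ lattice edges, and *long* otherwise.

A short walk uses a ghost edge at a vertex of $\Lambda_L$. By Fact 1, the definition of $\mu$ and (6), the total $\rho_j^+$-weight of short records is at most the $\phi_j^+$-probability that one of these ghost edges is open. This tends to zero as $j\to\infty$.

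For a long record, let $F'$ be its first $L$ traversed edges. They are lattice edges in $\Lambda_L$, and the parameters of $\phi_j^+$ and $\phi_j^-$ agree on all lattice edges. Theorem 1(c) gives
$$
\rho_j^+(\gamma)\le\rho_j^-(\gamma)\;\frac{t(h_j^+)}{t(h_j^-)}\;\frac{\phi_j^+(D(F'))}{\phi_j^-(D(F'))}.
$$
The first ratio tends to $5d/\varepsilon$. There are only finitely many possible sets $F'$. So by Lemma 7 and (17), the second ratio is at most $\beta_L/\varepsilon+o(1)$, uniformly in $\gamma$. Also $\sum_\gamma\rho_j^-(\gamma)\le1$ by (19).

Summing over $\gamma$ and using (16), we obtain
$$
0<\theta^1\le\liminf_j\phi_j^+(0\leftrightarrow\mathfrak g)\le\frac{5d}{\varepsilon^2}\,\beta_L\qquad\text{for every }L.
$$
This contradicts (18), and Theorem 3 is proved. ∎

## 5. Proof of Theorem 4

With Theorem 2 available, we can follow the arguments used for the Ising model in [22, 19, 12, 13]. Write $\tau_J(x,z)=\phi_J(x\leftrightarrow z)$. This is the increasing limit of the free box probabilities $\phi_{\Lambda_n,J}(x\leftrightarrow z)$.

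**(a)** Put
$$
\varphi_n(J)=t(J)\sum_{\substack{u\in\Lambda_n,\ y\notin\Lambda_n\\ u\sim y}}\phi_{\Lambda_n,J}(0\leftrightarrow u).
$$
By (4), $\tau_J(0,z)\le\varphi_n(J)\max_{y\in\Lambda_{n+1}}\tau_J(y,z)$ for $z\notin\Lambda_n$. If $\varphi_n(J)<1$, iteration gives exponential decay. Then $\chi(J)<\infty$, so $J\le J_c$.

Since $\varphi_n$ is continuous, it follows that $\varphi_n(J_c)\ge1$. Each $u\in\partial\Lambda_n$ has at most $d$ neighbours outside $\Lambda_n$, and (a) follows.

**(b)** By FKG and lattice symmetry, $\tau_J(0,u)^2\le\tau_J(0,2n\mathbf e)$ for $u\in\partial\Lambda_n$. Hence
$$
\tau_J(0,n\mathbf e)\le\phi_J(0\leftrightarrow\partial\Lambda_n)\le\sum_{u\in\partial\Lambda_n}\tau_J(0,u)\le|\partial\Lambda_n|\;\tau_J(0,2n\mathbf e)^{1/2}.
$$
The sequence $\tau_J(0,n\mathbf e)$ is supermultiplicative, so
$$
\psi(J)=\inf_n\Big(-\tfrac1n\log\tau_J(0,n\mathbf e)\Big)=\inf_{1\le n\le M}\Big(-\tfrac1n\log\phi_{\Lambda_M,J}(0\leftrightarrow n\mathbf e)\Big).
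$$
Thus $\psi$ is non-increasing and upper semicontinuous. By (a), $\tau_{J_c}(0,2n\mathbf e)\ge(d|\partial\Lambda_n|)^{-2}$, so $\psi(J_c)=0$. This proves (b).

**(c)** Work on a finite graph, and write $\tau_{xz}=\phi(x\leftrightarrow z)$. Let $e=uv$. Increasing $J_e$ by $s$ affects connections in the same way as adding a parallel edge with coupling $s$. It therefore changes $\tau_{xz}$ to
$$
\frac{(1-t(s))\,\tau_{xz}+t(s)\,\phi\big[q^{\mathbf 1\{u\leftrightarrow v\}}\mathbf 1\{x\leftrightarrow z\text{ in }\omega\cup\{e\}\}\big]}{1+(q-1)\,t(s)\,\tau_{uv}}.
$$
Differentiating at $s=0$ gives
$$
\partial_{J_e}\tau_{xz}=\phi\big(x\not\leftrightarrow z\text{ in }\omega,\ x\leftrightarrow z\text{ in }\omega\cup\{e\}\big)+(q-1)\big(\phi(x\leftrightarrow z,\,u\leftrightarrow v)-\tau_{xz}\tau_{uv}\big).
$$
The last bracket is non-negative by FKG, and $q-1\le1$. The two events displayed are disjoint, and both lie in $\mathcal F_A$ for $A=\{x\}\triangle\{z\}\triangle\{u\}\triangle\{v\}$. Hence
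$$
\partial_{J_e}\tau_{xz}\le\phi(\mathcal F_A)-\tau_{xz}\tau_{uv}\le\tau_{xu}\tau_{vz}+\tau_{xv}\tau_{uz}.
$$
The last step is (5) when the four points are distinct, and it is trivial otherwise.

Let $\chi_n(J)=\max_{x\in\Lambda_n}\sum_z\phi_{\Lambda_n,J}(x\leftrightarrow z)$, a locally Lipschitz function of $J$. Summing over $e$ and $z$ gives $\chi_n'\le2d\chi_n^2$ almost everywhere. Thus
$$
\frac1{\chi(J)}\le\frac1{\chi_n(J)}\le\frac1{\chi_n(J_c)}+2d(J_c-J).
$$
By (a), $\chi_n(J_c)\to\infty$, which proves (c). ∎

## 6. Simon's inequality fails for every $q>2$

Fix $q>2$. We use one result of Bollobás, Grimmett and Janson [6]. On the complete graph $K_n$ with $p=\lambda/n$, the critical value is
$$
\lambda_c=\frac{2(q-1)}{q-2}\log(q-1)<q.
$$
For $\lambda>\lambda_c$, the fraction $\Theta$ of vertices in the largest cluster converges in probability to a positive constant. The colouring argument below is also from [6].

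**Lemma 8.** There is $c_1>0$ with the following property. For every sufficiently small $\varepsilon>0$ and all large $n$, some $p\le q/n$ gives, for distinct vertices $y_1,y_2,z$ of $K_n$,
$$
\phi(y_1\leftrightarrow y_2)=\varepsilon,\qquad\kappa:=\phi(y_1\leftrightarrow y_2\leftrightarrow z)\ge c_1\varepsilon.
$$

*Proof.* Fix $\lambda'\in(\lambda_c,q)$. Choose $c_0>0$ so that $b:=1/q+c_0+\sqrt{2c_0}$ satisfies $\lambda'b<1$. For small $\varepsilon$ and large $n$, continuity in $p$ gives some $p\le\lambda'/n$ with $\phi(y_1\leftrightarrow y_2)=\varepsilon$.

Colour each cluster red independently with probability $1/q$. A red cluster then carries weight $1$ in place of $q$. So, given the red vertex set $R$, the red subgraph is an Erdős–Rényi graph with parameter $p$.

Fix $\sigma\in(0,c_0)$, and condition on a configuration with $\sigma\le\Theta\le c_0$. A chosen largest cluster is red with probability $1/q$. Independently, the number of other red vertices has mean at most $n/q$ and variance at most $c_0n^2$. By Chebyshev's inequality, with probability at least $1/(2q)$ we have both $|R|\le bn$ and a red cluster of size at least $\sigma n$.

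When $|R|\le bn$, the red graph is uniformly subcritical, so this last event has probability $o(1)$. Hence $\phi(\sigma\le\Theta\le c_0)\to0$ for every such $\sigma$. It follows that
$$
\varepsilon\le\phi[\Theta]\le\phi(\Theta>c_0)+o(1),\qquad\kappa\ge(c_0^3-o(1))\,\phi(\Theta>c_0).
$$
Take $c_1=c_0^3/2$. ∎

Add a vertex $x$ to this graph, and join it to $y_1$ and $y_2$ by edges with $t$-parameter $s$. Then $W=\{y_1,y_2\}$ separates $x$ from $z$. Put $Y=1+(q-1)s^2\varepsilon\ge1$. Summing over the states of the two new edges gives, in the enlarged graph,
$$
\begin{aligned}
Y\phi(x\leftrightarrow z)&=2s\varepsilon+(q-2)s^2\kappa,\\
Y\phi(x\leftrightarrow y_i)&=s+s\varepsilon+(q-2)s^2\varepsilon\le s(1+q\varepsilon),\\
Y\phi(y_i\leftrightarrow z)&=\varepsilon+s^2\big(\varepsilon+(q-2)\kappa\big)\le\varepsilon(1+qs^2).
\end{aligned}
$$
So (2) would imply
$$
1+\tfrac12(q-2)c_1s\le(1+q\varepsilon)(1+qs^2).
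$$
This is false if we first choose $s$ small and then $\varepsilon$ small. The proof of Theorem 2 is complete. ∎

Since $p\to0$ as $n\to\infty$, each new edge can be approximated by parallel edges of parameter $p$. So (2) also fails when all edge parameters are equal.

**Remark.** The use of a path expansion in Section 3 is in the spirit of the random-walk representation of Brydges, Fröhlich and Spencer [7]. For a survey of the Ising methods that Theorem 1 partly extends, see [8].

## References

1. M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, *Comm. Math. Phys.* 86 (1982).
2. M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, *Comm. Math. Phys.* 334 (2015).
3. M. Aizenman, R. Fernández, On the critical behavior of the magnetization in high-dimensional Ising models, *J. Stat. Phys.* 44 (1986).
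4. J. E. Björnberg, *Graphical representations of Ising and Potts models*, arXiv:1011.2683, §4.4.
5. T. Bodineau, Translation invariant Gibbs states for the Ising model, *Probab. Theory Related Fields* 135 (2006).
6. B. Bollobás, G. Grimmett, S. Janson, The random-cluster model on the complete graph, *Probab. Theory Related Fields* 104 (1996).
7. D. Brydges, J. Fröhlich, T. Spencer, The random walk representation of classical spin systems and correlation inequalities, *Comm. Math. Phys.* 83 (1982).
8. H. Duminil-Copin, *Lectures on the Ising and Potts models on the hypercubic lattice*, arXiv:1707.00520.
9. H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$, *Ann. Sci. Éc. Norm. Supér.* 54 (2021).
10. H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, *Ann. of Math.* 189 (2019).
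11. H. Duminil-Copin, V. Sidoravicius, V. Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$, *Comm. Math. Phys.* 349 (2017).
12. H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, *Comm. Math. Phys.* 343 (2016).
13. J. Glimm, A. Jaffe, $\varphi^4_2$ quantum field model in the single-phase region: differentiability of the mass and bounds on critical exponents, *Phys. Rev. D* 10 (1974).
14. G. Grimmett, Flows and ferromagnets, arXiv:math/0509127.
15. G. Grimmett, *The Random-Cluster Model*, Springer, 2006.
16. G. Grimmett, S. Janson, Random even graphs, *Electron. J. Combin.* 16 (2009).
17. J. Jiang, S. Lang, Y. Sun, A connection inequality for the random-cluster model, arXiv:2610.26419.
18. J. L. Lebowitz, GHS and other inequalities, *Comm. Math. Phys.* 35 (1974).
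19. E. H. Lieb, A refinement of Simon's correlation inequality, *Comm. Math. Phys.* 77 (1980).
20. C. M. Newman, Gaussian correlation inequalities for ferromagnets, *Z. Wahrsch. Verw. Gebiete* 33 (1975).
21. A. Raoufi, Translation-invariant Gibbs states of the Ising model: general setting, *Ann. Probab.* 48 (2020).
22. B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980).
23. L. Zhang, M. Michel, E. M. Elçi, Y. Deng, Loop-cluster coupling and algorithm for classical statistical models, arXiv:1909.02719.
24. *The supercritical loop O(1) and random current models: uniqueness and mixing*, arXiv:2603.28520, §5.
25. *On reversing the Simon–Lieb inequality in high-dimensional percolation*, arXiv:2605.30299.
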